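\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}^{r}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\dint}{\,\mathrm{d}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PSD}{PSD}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\scpr}{\langle}{\rangle}

\newtheorem{theorem}{Theorem}[section]
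\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Non-polytopal local maximizers of the isotropic constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{isotropic constant, local maximizer, positive semidefinite cone, Wishart distribution}

\begin{document}

\begin{abstract}
We show that in every dimension $n\geq 5$, the isotropic constant has local maximizers that are not simplices, and not even polytopes. Our main result asserts that for $m\geq 3$, the set of positive semidefinite $m\times m$ matrices of trace one and all iterated pyramids over this set are strict local maximizers modulo affine maps, with a quadratic stability estimate. Local maximality refers to the Hausdorff metric on the space of all convex bodies. These bodies have an infinite-dimensional space of perturbations on which the first variation vanishes. We control these perturbations by a spectral gap for symmetric tensor fields on the sphere.
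\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K\subset\R^n$ be a convex body, i.e., a compact convex set with non-empty interior. We write $c_K$ and $A_K$ for the mean and the covariance matrix of the uniform distribution on $K$. The \emph{isotropic constant} of $K$ is the affine invariant $L_K>0$ defined by
\[
L_K^{2n}=\frac{\det A_K}{\vol(K)^2}.
\]
We call $K$ a \emph{local maximizer} if $L_{K'}\leq L_K$ for all convex bodies $K'$ in some Hausdorff neighborhood of $K$. A local maximizer is \emph{strict} if, in some neighborhood, equality holds only for affine images of $K$.

Bourgain's slicing problem \cite{bou86}, which asks for a dimension-free upper bound on $L_K$, was settled by Klartag and Lehec \cite{kl25} using a bound of Guan \cite{gua24}. In October 2026, a preprint by OpenAI \cite{oai26} announced the sharp form of this result: in each dimension, the simplices $\Delta_n$ are the only global maximizers. Its proof is based on optimal transport and on extensive numerical computations; see \cite{km26} for a discussion and for a short proof of a non-sharp bound.

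An older approach to the sharp bound is variational. One deforms a given body so as to increase $L_K$, and hopes that only the simplices resist all deformations. This works in the plane, where every local maximizer is a triangle \cite{ccg99,sar10}. In higher dimensions, the approach has produced a series of necessary conditions. Campi, Colesanti and Gronchi \cite{ccg99} showed that a local maximizer admits no non-trivial two-sided parallel chord movement. Meyer and Reisner \cite{mr16} ruled out boundary points with positive generalized Gauss curvature. Rademacher \cite{rad16} proved that a simplicial polytope that maximizes $L_K$ is a simplex, and a single simplicial vertex of a polytopal local maximizer leads to the same conclusion (see \cite[Thm.~1.2]{kip24}). Most recently, Kipp \cite{kip24} bounded the dimension of the cone of Minkowski summands of the polar of a local maximizer by $\frac12(n^2+3n)$. As pointed out in \cite[Sect.~7]{kip24}, no example of a local maximizer was known for $n\geq 3$. The result of \cite{oai26} supplies the simplex, but it says nothing about other local maximizers.

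All of these results are consistent with the simplex being the only local maximizer, and several of them suggest that a local maximizer should at least be a polytope. The purpose of this article is to show that both statements fail in every dimension $n\geq5$.

Let $\Sym_m$ be the space of real symmetric $m\times m$ matrices and let $\PSD_m\subset\Sym_m$ be the cone of positive semidefinite matrices. For $k\geq0$, we consider
\[
S_{m,k}\coloneqq\{(X,s)\in\PSD_m\times\R_{\geq0}^k\mid \Tr X+s_1+\dots+s_k=1\}
\]
as a convex body in its affine hull. The body $S_{m,0}$ is the set of real density matrices, also called the \emph{spectraplex}, and $S_{m,k}$ is a $k$-fold pyramid over it. Our main result reads as follows.

\begin{theorem}\label{thm_main}
Let $m\geq3$, $k\geq0$ and $n=\frac{m(m+1)}2+k-1$. There exist a constant $c>0$ and a Hausdorff neighborhood of $S=S_{m,k}$ such that every $n$-dimensional convex body $K$ in this neighborhood satisfies
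\[
L_K\leq L_S-c\cdot\inf_A\,\vol\big(A(K)\mathbin{\triangle}S\big)^2,
\]
where $A$ ranges over the invertible affine maps. In particular, $S_{m,k}$ is a strict local maximizer of the isotropic constant.
\end{theorem}

The assumption $m\geq3$ cannot be weakened to $m\geq 2$: the body $S_{2,0}$ is a disk, which \emph{minimizes} the isotropic constant. The smallest example covered by Theorem \ref{thm_main} is the five-dimensional body $S_{3,0}$. At almost every point of its boundary, two of the four principal curvatures are positive.

\begin{corollary}\label{cor_main}
In every dimension $n\geq5$, there are at least $\lfloor\frac12(\sqrt{8n+9}-5)\rfloor\geq1$ pairwise affinely inequivalent strict local maximizers of the isotropic constant that are not polytopes. Every number in the interval
\[
\big[e^{-1/4}/\sqrt{2\pi},\;1/e\big]\approx[0.311,\,0.368]
\]
is a limit of isotropic constants of such local maximizers as $n\to\infty$.
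\end{corollary}

Since $L_{\Delta_n}\to1/e$, a local maximizer can thus miss the value of the simplex by a constant factor. No necessary condition for local maximality can single out the simplex when $n\geq5$.

The closest earlier appearance of the spectraplex in this context is in the work of Klartag \cite{kla18}. He studied projective perturbations by means of exponential measures on cones and observed that sections of homogeneous cones, such as balls, simplices and spectraplexes, satisfy a common identity between the isotropic constant and the Mahler volume. We borrow the cone formalism from there. The first and second variations of $L_K$ were computed by Rademacher \cite{rad16} and Kipp \cite{kip24}, and our facewise linear maps are a curved counterpart of the facewise affine maps in \cite[Sect.~5]{kip24}. We derive everything we need directly, and we do not use \cite{oai26}.

Let us describe the proof. A body near $S$ is encoded by a function $g$ on the boundary of the cone over $S$, which is concave on each face. In Section \ref{sect_expansion}, we bound $\log (L_K/L_S)$ by a linear and a quadratic term in $g$. In Section \ref{sect_along}, we show that the linear term is a weighted integral of the Laplacian of $g$ along the faces, and hence non-positive. It vanishes when $g$ is linear on each face. The spectraplex has a continuum of maximal faces, so such functions form an infinite-dimensional space, and the quadratic term is positive on them. The point is that tilting each face separately destroys convexity. Restoring convexity has a second-order cost, given by a Dirichlet form. In Section \ref{sect_facewise}, we diagonalize this form and show that it exceeds the quadratic term on a complement of the affine perturbations. In Section \ref{sect_across}, we prove that every convex competitor has to pay this cost. The pieces are put together in Section \ref{sect_proof}, and some open questions are collected in Section \ref{sect_concluding}.

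\section{An expansion of the isotropic constant}\label{sect_expansion}

We fix $m\geq3$ and $k\geq0$, write $S=S_{m,k}$, and set
\[
r=m-1,\qquad a=\frac{m+1}2,\qquad b=\frac{m+2}2,\qquad M=ma,\qquad N=M+k=n+1.
\]
We note that $rb=M-1$. Unless stated otherwise, positive constants $c,C$ depend only on $m$ and $k$. We equip $\cX\coloneqq\Sym_m\times\R^k$ with the scalar product $\Tr(XX')+s\cdot s'$, and we put $\tr(X,s)\coloneqq\Tr X+\sum_is_i$ and $\cC\coloneqq\PSD_m\times\R^k_{\geq0}$. All convex bodies lie in the hyperplane $\{\tr=1\}$.

Let $P_K$ be the probability measure on the cone $\pos K$ with density $e^{-\tr}/Z_K$, and let $\Sigma_K$ be its covariance matrix. It is the law of $\rho y$, where $y$ is uniform in $K$ and $\rho$ is an independent Gamma variable of shape $N$. Therefore $\int\tr\dint P_K=N$, the number $Z_K$ is proportional to $\vol(K)$, and $\Sigma_K=N(N+1)A_K+Nc_Kc_K^\tp$ (cf.\ \cite[Sect.~2]{kla18}). Here $A_K$ is extended by zero to the normal direction of $\{\tr=1\}$. It follows that
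\begin{equation}\label{eq_cone}
\tfrac12\log\det\Sigma_K-\log Z_K=n\log L_K+\text{const},
\end{equation}
with a constant that depends only on $n$.

We write $\mathcal W_p(\beta)$ for the Wishart distribution on $\PSD_p$ with density proportional to $(\det Y)^{\beta-(p+1)/2}e^{-\Tr Y}$. Its first two moments are \cite[Ch.~3]{mui82}
\begin{equation}\label{eq_moments}
\E Y=\beta I,\qquad \E\,Y_{ij}Y_{i'j'}=\beta^2\delta_{ij}\delta_{i'j'}+\tfrac\beta2(\delta_{ii'}\delta_{jj'}+\delta_{ij'}\delta_{ji'}).
\end{equation}
We have $P_S=\mathcal W_m(a)\otimes\mathcal W_1(1)^{\otimes k}$, where $\mathcal W_1(1)$ is the standard exponential law. The first variation of the isotropic constant at $S$ is governed by the polynomial
\begin{equation}\label{eq_omega}
\omega(X,s)\coloneqq\frac{\Tr X^2}{m+1}-2\Tr X+M-1+\sum_{i=1}^k\frac{s_i^2-4s_i+2}2.
\end{equation}

\begin{lemma}\label{lem_upper}
Let $\nu$ be the signed measure with density $(\mathbf 1_{\pos K}-\mathbf 1_{\cC})e^{-\tr}/Z_S$. Then
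\[
n\log\frac{L_K}{L_S}\leq\frac{Z_S}{Z_K}\int\omega\dint\nu.
\]
\end{lemma}

\begin{proof}
Let $\xi=((X-aI)/\sqrt a,\,s_1-1,\dots,s_k-1)$. By \eqref{eq_moments}, $\xi$ has mean zero and identity covariance under $P_S$. We have $\omega+1=\frac12(|\xi|^2-N)-(\tr-N)$, so $\int(\omega+1)\dint P_S=0$. With $z=Z_K/Z_S=1+\nu(\cX)$, we obtain
\[
\tfrac12\log\det(\Sigma_S^{-1}\Sigma_K)\leq\tfrac12\int(|\xi|^2-N)\dint P_K=\int(\omega+1)\dint P_K=\frac1z\int\omega\dint\nu+1-\frac1z.
\]
The claim follows from \eqref{eq_cone} and $1-1/z\leq\log z$.
\end{proof}

Next, we introduce coordinates adapted to $\bd\cC$. This boundary consists of the $k$ facets $\cC\cap\{s_i=0\}$ and of a \emph{curved part}, which is the union of the faces
\[
F_v\coloneqq\{(Y,s)\in\cC\mid Yv=0\}\cong\PSD_r\times\R^k_{\geq0},\qquad v\in\Sph.
\]
On $F_v$, we regard $Y$ as an operator on $v^\bot$. Let $\pi_0$ be the probability measure on the curved part under which $v$ is uniform and, given $v$, the pair $(Y,s)$ has the law $\mathcal W_r(b)\otimes\mathcal W_1(1)^{\otimes k}$. The density of $\mathcal W_r(b)$ is proportional to $\det Y\,e^{-\Tr Y}$. For $1\leq i\leq k$, let $\pi_i$ be the image of $P_S$ under the map that sets $s_i$ to zero. We write $\E_i$ and $\norm{\cdot}_i$ for the expectation and the $L^2$-norm with respect to $\pi_i$, and we put $\norm{\cdot}^2\coloneqq\sum_{i=0}^k\norm{\cdot}_i^2$. Under each $\pi_i$, the variable $\tr y$ is Gamma distributed and independent of $y/\tr y$. Hence, for every polynomial $Q$,
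\begin{equation}\label{eq_homog}
\E_i\big[G^2\,|Q|\,e^{\tr/2}\big]\leq C_Q\norm{G}_i^2\quad\text{for all $1$-homogeneous functions $G$.}
\end{equation}

Let $\eta\in(0,1]$ be a parameter, to be fixed in Section \ref{sect_proof}, and put
\[
\mathbf e\coloneqq(I,\eta,\dots,\eta),\qquad T\coloneqq\tr\mathbf e=m+k\eta.
\]
Choosing $\eta$ small will allow us to ignore the ridges along which the facets meet the curved part. Every $x\in\cX$ can be written uniquely as $x=y+t\mathbf e$ with $y\in\bd\cC$ and $t\in\R$. In these coordinates,
\begin{equation}\label{eq_polar}
\frac{e^{-\tr x}}{Z_S}\dint x=e^{-Tt}\dint t\,\Big(m\dint\pi_0(y)+\eta\sum_{i=1}^k\dint\pi_i(y)\Big).
\end{equation}
On the facets, this is immediate. On the curved part, it follows from the formula for Lebesgue measure on $\Sym_m$ in terms of eigenvalues: the differences between the smallest eigenvalue $t$ and the other eigenvalues contribute the factor $\det Y$, and the constant $m$ is determined by the case $k=0$.

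For a convex body $K$ that contains $\mathbf e/T$ in its interior, we define
\[
\Lambda_K(x)\coloneqq\max\{t\mid x-t\mathbf e\in\pos K\},\qquad g=g_K\coloneqq\Lambda_K|_{\bd\cC},\qquad\varepsilon(K)\coloneqq\max_{\bd\cC\setminus\{0\}}\frac{|g|}{\tr}.
\]
The function $\Lambda_K$ is concave and $1$-homogeneous, it satisfies $\Lambda_K(x+t\mathbf e)=\Lambda_K(x)+t$, and $\pos K=\{y+t\mathbf e\mid t\geq-g(y)\}$. For example, $\Lambda_S(X,s)=\min\{\lambda_{\min}(X),s_1/\eta,\dots,s_k/\eta\}$ and $g_S=0$. The function $\tr x-T\Lambda_K(x)$ is the gauge of $K-\mathbf e/T$, evaluated at $x-(\tr x)\mathbf e/T$. So $K\to S$ in the Hausdorff metric if and only if $\varepsilon(K)\to0$. From now on, the symbol $o(\cdot)$ refers to this limit, with $\eta$ fixed.

We define a quadratic form on $1$-homogeneous functions by
\begin{equation}\label{eq_P}
\cP(G)\coloneqq\frac12\,\E_0\Big[G^2\Big(m\omega+2m-\frac{\Tr Y}a\Big)\Big].
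\end{equation}
By \eqref{eq_homog}, it is bounded with respect to $\norm{\cdot}_0$.

\begin{proposition}\label{prop_expansion}
There is a constant $C_1$, independent of $\eta$, such that
\[
\int\omega\dint\nu\leq m\E_0[g\omega]+\eta\sum_{i=1}^k\E_i[g\omega]+m\cP(g)+C_1\eta\norm g_0^2+C_1\sum_{i=1}^k\norm g_i^2+o(\norm g^2).
\]
Moreover, $\vol(K\mathbin{\triangle}S)=O(\norm g)$ as $K\to S$.
\end{proposition}

\begin{proof}
By \eqref{eq_polar}, we have to integrate
\[
\int_{-g(y)}^0\omega(y+t\mathbf e)e^{-Tt}\dint t=g\omega+\frac{g^2}2(T\omega-\partial_{\mathbf e}\omega)+R
\]
against $m\pi_0+\eta\sum_i\pi_i$. For $K$ near $S$, the remainder satisfies $|R|\leq C\varepsilon(K)g^2(1+\tr)^3e^{\tr/2}$, so it contributes $o(\norm g^2)$ by \eqref{eq_homog}. On the curved part, we have
\[
T\omega-\partial_{\mathbf e}\omega=m\omega+2m-\frac{\Tr Y}a+\eta\Big(k\omega-\sum_i(s_i-2)\Big).
\]
Applying \eqref{eq_homog} to the last summand and to the quadratic terms on the facets gives the first claim. The total variation of $\nu$ is a constant multiple of $\vol(K\mathbin\triangle S)$, and by \eqref{eq_polar} and \eqref{eq_homog} it is $O(\norm g)$.
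\end{proof}

\section{Convexity along the faces}\label{sect_along}

In this section, a \emph{face} is one of the cones $F_v$ or one of the $k$ facets. For a function $G$ on $\PSD_p$, we put
\[
\Delta_YG\coloneqq\sum_\alpha D^2G(H_\alpha,H_\alpha),\qquad H_\alpha\coloneqq Y^{1/2}E_\alpha Y^{1/2},
\]
where $(E_\alpha)$ is an orthonormal basis of $\Sym_p$. We have
\begin{equation}\label{eq_HH}
\sum_\alpha(H_\alpha)_{ij}(H_\alpha)_{i'j'}=\tfrac12(Y_{ii'}Y_{jj'}+Y_{ij'}Y_{ji'}).
\end{equation}
On each face, we consider the operator
\[
\Delta G\coloneqq\frac1{m+1}\Delta_YG+\frac12\sum_js_j^2\,\partial_{s_j}^2G=\sum_\zeta D^2G(\zeta,\zeta).
\]
Here $Y$ is the matrix component, which has size $p=r$ on $F_v$ and $p=m$ on the facets. The symbol $\zeta$ runs through the vector fields $(H_\alpha/\sqrt{m+1},0)$ and $(0,s_je_j/\sqrt2)$, which are tangent to the face.

\begin{lemma}\label{lem_stein}
Let $G$ be homogeneous of degree $1$ or $2$ and smooth on each face away from the origin. Then $\E_i[G\omega]=\E_i[\Delta G]$ for $i=0,\dots,k$.
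\end{lemma}

\begin{proof}
Let $Y\sim\mathcal W_p(\beta)$ and $q=\frac{p+1}2$. We write $\partial G=(\partial_{ij}G)$ for the gradient in $\Sym_p$, so that $\partial_{ij}Y_{i'j'}=\frac12(\delta_{ii'}\delta_{jj'}+\delta_{ij'}\delta_{ji'})$. Differentiating the change of variables $Y\mapsto AYA^\tp$ at $A=I$ gives the Stein--Haff identity (cf.\ \cite{haf79})
\[
\E[Y\partial G]=\E[(Y-\beta I)G].
\]
We apply its $(i,j)$-entry to the functions $(Y\partial G)_{ji}$ and $Y_{ji}G$ and sum over $i$ and $j$. This yields
\begin{align*}
\E[\Delta_YG]+q\,\E\Tr(Y\partial G)&=\E\Tr(Y^2\partial G)-\beta\,\E\Tr(Y\partial G),\\
\E\Tr(Y^2\partial G)+q\,\E[G\Tr Y]&=\E[G(\Tr Y^2-\beta\Tr Y)].
\end{align*}
Together with $\E\Tr(Y\partial G)=\E[G(\Tr Y-p\beta)]$, we obtain
\[
\frac{\E[\Delta_YG]}{\beta+q}=\E\Big[G\Big(\frac{\Tr Y^2}{\beta+q}-2\Tr Y+p\beta\Big)\Big].
\]
For $(p,\beta)=(r,b)$, $(m,a)$ and $(1,1)$, the pair $(\beta+q,p\beta)$ equals $(m+1,M-1)$, $(m+1,M)$ and $(2,1)$, respectively. Summing over the factors of a face gives \eqref{eq_omega}. On the $i$-th facet, the constant $M$ arises in \eqref{eq_omega} because the $i$-th summand equals $1$ at $s_i=0$.
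\end{proof}

We call $K$ \emph{smooth} if its boundary is of class $C^\infty$. In this case, $\Lambda_K$ is smooth outside the line $\R\mathbf e$. Since $g$ is concave on each face, Lemma \ref{lem_stein} gives
\begin{equation}\label{eq_D}
\cD_i\coloneqq-\E_i[g\omega]=-\E_i[\Delta g]\geq0\qquad(i=0,\dots,k).
\end{equation}
Thus the first-order terms in Proposition \ref{prop_expansion} have the right sign. They also control the distance of $g$ from the functions that are linear on each face. Let $u_i$ denote the function obtained by projecting $g$, on each face in the support of $\pi_i$, onto the linear functions. The projection is orthogonal with respect to $\pi_i$, conditioned on $v$ if $i=0$.

\begin{lemma}\label{lem_hardy}
If $K$ is smooth, then $\norm{g-u_i}_i^2\leq C\varepsilon(K)\,\cD_i$ for $i=0,\dots,k$.
\end{lemma}

\begin{proof}
It suffices to treat a single face. By homogeneity, we may integrate over its base $D$ in $\{\tr=1\}$, with the weight $\rho=\det Y$ for $F_v$ and $\rho=1$ for a facet. Let $h=-g$, and let $\lambda(y)$ be the minimum of the eigenvalues of $Y$ and of those coordinates $s_j$ that do not vanish identically on the face. Since $h$ is convex, \eqref{eq_HH} implies $\Delta h\geq c\lambda^2\Tr D^2h$.

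We fix a closed ball $B$ in the relative interior of $D$. For $x\in B$, let $\ell_x=Dh(x)$ be the tangent linear function. For $y\in D$ and $z=(1-t)x+ty$, Taylor's formula gives
\[
0\leq h(y)-\ell_x(y)\leq C\int_0^1(1-t)\Tr D^2h(z)\dint t.
\]
We integrate this inequality against $\rho(y)\dint y\dint x$. For $t\geq\frac12$, we replace the variable $y$ by $z$. Here $\rho(y)\leq2^r\rho(z)$ and $1-t\leq C\lambda(z)$, so the integration over $t$ produces a factor of at most $C\lambda(z)^2$. For $t\leq\frac12$, we replace $x$ by $z$. Here $z$ stays in a compact subset of the relative interior of $D$, on which $\lambda^2\rho\geq c$. In both cases, the Jacobian factor is bounded. Hence there is an $x\in B$ with
\[
\int_D|h-\ell_x|\,\rho\leq C\int_D\lambda^2\Tr D^2h\;\rho\leq C\int_D\Delta h\;\rho.
\]
The function $h$ is convex with $|h|\leq\varepsilon(K)$ on $D$, so $|h-\ell_x|\leq C\varepsilon(K)$ on $D$. Therefore $\int_D(h-\ell_x)^2\rho\leq C\varepsilon(K)\int_D\Delta h\,\rho$, and the orthogonal projection does at least as well as $\ell_x$.
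\end{proof}

\section{Facewise linear maps}\label{sect_facewise}

In this section, we work on the curved part of $\bd\cC$. Neither $K$ nor $\eta$ plays a role here.

\begin{definition}
A function $u\in L^2(\pi_0)$ is called \emph{facewise linear} if
\[
u(Y,s)=\scpr{\Phi(v),Y}+\sum_{i=1}^k\theta_i(v)s_i\qquad\text{on }F_v,
\]
where $\Phi(v)$ is a symmetric operator on $v^\bot$ and $\theta_i(v)\in\R$. We denote the space of facewise linear maps by $\cH$.
\end{definition}

Thus $\Phi$ is a symmetric $2$-tensor field on $\Sph$. Since $F_v=F_{-v}$, the coefficients $\Phi$ and $\theta_i$ are even functions of $v$. We call $u$ smooth if its coefficients are, and we write $\norm u_{H^2}$ for their Sobolev norm. Throughout, we use the notation
\[
p\coloneqq\Tr\Phi,\qquad\Phi^\circ\coloneqq\Phi-\frac prI,\qquad\theta\coloneqq\sum_i\theta_i,\qquad\psi\coloneqq\frac{M+1}r\,p+\theta.
\]
Integrals over $\Sph$ refer to the uniform probability measure. By \eqref{eq_moments},
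\begin{equation}\label{eq_norm}
\norm u_0^2=\int_{\Sph}\Big(b|\Phi^\circ|^2+\frac brp^2+(bp+\theta)^2+\sum_i\theta_i^2\Big).
\end{equation}

To differentiate across the faces, we parameterize the curved part by
\[
\mathrm{SO}(m)\times\PSD_r\times\R^k_{\geq0}\ni(R,Y,s)\mapsto(RYR^\tp,s),
\]
where $Y$ is padded with a zero row and column and $v=Re_m$. The measure $\pi_0$ is the image of a product measure whose first factor is the Haar measure. For $\tau\in\R^r=e_m^\bot$, let $A_\tau\coloneqq\tau e_m^\tp-e_m\tau^\tp$. We define the \emph{horizontal gradient} $\nabla G\in\R^r$ by
\[
\tau\cdot\nabla G\coloneqq\frac{\mathrm d}{\mathrm dt}G(Re^{tA_\tau},Y,s)\Big|_{t=0}.
\]
By the invariance of the Haar measure, the components $\nabla_1,\dots,\nabla_r$ can be integrated by parts. On the coefficients of a facewise linear map, $\nabla$ acts as the covariant derivative of $\Sph$.

For each of the vector fields $\zeta$ from Section \ref{sect_along}, let $H_\zeta$ be its matrix component. We put
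\[
W_\zeta G\coloneqq\partial_\zeta\nabla G-H_\zeta Y^{-1}\nabla G,\qquad\cE(u,u')\coloneqq\frac12\,\E_0\sum_\zeta(W_\zeta u)^\tp Y^{-1}(W_\zeta u')
\]
for smooth $u,u'\in\cH$, and $\cE(u)\coloneqq\cE(u,u)$. The integral converges because the density of $Y$ contains the factor $\det Y$.

The form $\cE$ has the following heuristic meaning, which is not needed for the proofs. If we perturb each constraint $v^\tp Xv\geq0$ by $tu$, then the resulting cone has $g=tu-\frac{t^2}4\nabla u^\tp Y^{-1}\nabla u+\dots$, and $t^2\cE(u)$ is the leading term of $\cD_0$. In view of Proposition \ref{prop_expansion}, we therefore have to compare $\cE$ with $\cP$.

\begin{lemma}\label{lem_formula}
For smooth $u\in\cH$, the form $\mathcal B\coloneqq\frac{2(m+1)}b(\cE-\cP)$ is given by
\begin{align*}
\mathcal B(u)=\int_{\Sph}\Big[&(m+\tfrac32)|\nabla\Phi^\circ|^2-2|\dv\Phi^\circ|^2-(2m^2+3m-1)|\Phi^\circ|^2-2\dv\Phi^\circ\cdot\nabla\psi\\
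&+\frac{m+1}{m^2+m+2}\Big((m-2)|\nabla\psi|^2-2m(m-1)\psi^2\Big)+\frac{\Gamma(\theta)}{M+1}+\sum_i\Gamma(\theta_i)\Big],
\end{align*}
where $\Gamma(f)\coloneqq\big((3m+2)|\nabla f|^2-(12M+4)f^2\big)/(m+2)$.
\end{lemma}

\begin{proof}
We write $\Psi_w=\nabla_w\Phi$, $d=\dv\Phi$ and $J=\sum_{w,i,j}\nabla_w\Phi_{ij}\nabla_i\Phi_{wj}$. The vector $z=\nabla u$ has the components $z_w=\scpr{\Psi_w,Y}+\sum_is_i\nabla_w\theta_i$. By \eqref{eq_HH} and $\sum_\alpha E_\alpha^2=\frac m2I$, we have
\begin{align*}
\sum_\zeta|Y^{-1/2}W_\zeta u|^2={}&\frac1{m+1}\Big[\sum_{w,w'}(Y^{-1})_{ww'}\Tr(\Psi_wY\Psi_{w'}Y)-2d\cdot z+\frac m2z^\tp Y^{-1}z\Big]\\
&+\frac12\sum_is_i^2\,\nabla\theta_i^\tp Y^{-1}\nabla\theta_i.
\end{align*}
Integration by parts against $\det Y\,e^{-\Tr Y}$ gives $\E[(Y^{-1})_{ww'}G]=\delta_{ww'}\E G-\E\,\partial_{ww'}G$ for polynomials $G$. Combining this with \eqref{eq_moments}, we find for fixed $v$ that $\E Y^{-1}=I$, $\E z=b\nabla p+\nabla\theta$, and
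\begin{align*}
\E\sum_{w,w'}(Y^{-1})_{ww'}\Tr(\Psi_wY\Psi_{w'}Y)&=b\big[(b+\tfrac12)|\nabla\Phi|^2+\tfrac12|\nabla p|^2-|d|^2-J\big],\\
\E\,z^\tp Y^{-1}z&=b|\nabla\Phi|^2+|\E z|^2-2d\cdot\E z+\sum_i|\nabla\theta_i|^2.
\end{align*}
On the unit sphere, $\sum_w[\nabla_w,\nabla_i]\Phi_{wj}=r\Phi^\circ_{ij}$, and hence $\int J=\int(|d|^2-r|\Phi^\circ|^2)$. Using $\E s_i^2=2$, we arrive at
\begin{equation}\label{eq_E_explicit}
\begin{aligned}
\frac{2(m+1)}b\cE(u)=\int_{\Sph}\Big[&(m+\tfrac32)|\nabla\Phi|^2-2|d|^2+r|\Phi^\circ|^2+\frac{m^2+2m+2}4|\nabla p|^2\\
&-(m+2)\,d\cdot\nabla p+\nabla\theta\cdot(m\nabla p-2d)\\
&+\frac m{m+2}|\nabla\theta|^2+\frac{3m+2}{m+2}\sum_i|\nabla\theta_i|^2\Big].
\end{aligned}
\end{equation}

We turn to $\cP$. By Lemma \ref{lem_stein}, we have $\cP(u)=\frac m2\E_0\Delta(u^2)+\frac12\E_0[u^2(2m-\Tr Y/a)]$. For fixed $v$, \eqref{eq_moments} and \eqref{eq_HH} give
\[
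\E\Delta(u^2)=\frac ba\Big[(b+\tfrac12)|\Phi|^2+\tfrac12p^2\Big]+2\sum_i\theta_i^2.
\]
If $G$ is homogeneous of degree $j$ in $Y$, then $\E[G\Tr Y]=(M-1+j)\E G$. Therefore
\[
\E\Big[u^2\Big(2m-\frac{\Tr Y}a\Big)\Big]=\Big(m-\frac1a\Big)(b|\Phi|^2+b^2p^2)+2mbp\theta+\Big(m+\frac1a\Big)\Big(\theta^2+\sum_i\theta_i^2\Big).
\]
Adding up, we get
\begin{equation}\label{eq_P_explicit}
\begin{aligned}
\frac{2(m+1)}b\cP(u)=\int_{\Sph}\Big[&(2m^2+4m-2)|\Phi|^2+\big((m+2)M-2\big)p^2+4Mp\theta\\
&+\frac{4(M+1)}{m+2}\theta^2+\frac{12M+4}{m+2}\sum_i\theta_i^2\Big].
\end{aligned}
\end{equation}

We subtract \eqref{eq_P_explicit} from \eqref{eq_E_explicit} and insert $|\Phi|^2=|\Phi^\circ|^2+p^2/r$, $|\nabla\Phi|^2=|\nabla\Phi^\circ|^2+|\nabla p|^2/r$ and $d=\dv\Phi^\circ+\nabla p/r$. Since $m+2+4/r=2(M+1)/r$, the terms that contain $\Phi^\circ$ are as claimed. So are the terms $\Gamma(\theta_i)$. With
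\[
Q(f,f')\coloneqq\frac{(m-2)(m+1)}{2r}\nabla f\cdot\nabla f'-2Mff',
\]
the remaining terms are
\[
\frac{M+1}rQ(p,p)+2Q(p,\theta)+\frac{m|\nabla\theta|^2-4(M+1)\theta^2}{m+2}=\frac r{M+1}Q(\psi,\psi)+\frac{\Gamma(\theta)}{M+1}.
\]
As $2(M+1)=m^2+m+2$, this completes the proof.
\end{proof}

To diagonalize $\mathcal B$, we use the classical decomposition of tensor fields on the sphere \cite{yor74,ro84,cm84}. Let
\[
\mu=\mu_\ell\coloneqq\ell(\ell+m-2),\qquad\kappa=\kappa_\ell\coloneqq\frac{r-1}r(\mu_\ell-r).
\]
The space of square-integrable trace-free symmetric $2$-tensor fields on $\Sph$ is the orthogonal sum of the following finite-dimensional spaces, where $\ell\geq2$.
\begin{enumerate}
\item[($\mathsf T_\ell$)] Divergence-free fields with $\nabla^*\nabla\Phi=(\mu-2)\Phi$. As $m\times m$ matrices, they have entries that are homogeneous polynomials of degree $\ell$ in $v$. These spaces are trivial if $r=2$.
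\item[($\mathsf V_\ell$)] Symmetrized covariant derivatives $\Phi$ of divergence-free vector fields $V$ with $\nabla^*\nabla V=(\mu-1)V$. The components of $V$ in $\R^m$ are homogeneous polynomials of degree $\ell$. We have $\nabla^*\nabla\Phi=(\mu-r-2)\Phi$, $\dv\Phi=-\frac12(\mu-r)V$ and $\int|\dv\Phi|^2=\frac12(\mu-r)\int|\Phi|^2$.
\item[($\mathsf S_\ell$)] Trace-free Hessians $\Phi=\Hess^\circ\varphi$ of spherical harmonics $\varphi$ of degree $\ell$. We have $\nabla^*\nabla\Phi=(\mu-2r)\Phi$, $\dv\Phi=-\kappa\nabla\varphi$ and $\int|\Phi|^2=\mu\kappa\int\varphi^2$.
\end{enumerate}
The even fields are those in $\mathsf T_\ell$ and $\mathsf S_\ell$ with $\ell$ even and those in $\mathsf V_\ell$ with $\ell$ odd. Let $\cH_\ell$ be the space of $u\in\cH$ for which $\Phi^\circ\in\mathsf T_\ell\oplus\mathsf V_\ell\oplus\mathsf S_\ell$ (with $\Phi^\circ=0$ if $\ell<2$) and for which $p$ and the $\theta_i$ are spherical harmonics of degree $\ell$. Then $\cH=\bigoplus_\ell\cH_\ell$ and $\cH_1=\{0\}$. By \eqref{eq_norm}, \eqref{eq_P_explicit} and Lemma \ref{lem_formula}, this sum is orthogonal with respect to each of the forms $\norm\cdot_0^2$, $\cP$, $\mathcal B$ and $\cE$.

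Next, we single out directions that come from affine maps. For a homogeneous harmonic polynomial $\varphi$ of degree $4$ on $\R^m$, let $u_\varphi\in\cH_4$ have the coefficients $\Phi=D^2\varphi(v)|_{v^\bot}$ and $\theta_i=0$. This $\Phi$ is the spherical Hessian of $\varphi$ plus $4\varphi I$, so
\begin{equation}\label{eq_trivial4}
\Phi^\circ=\Hess^\circ\varphi,\qquad p=(4r-\mu_4)\varphi=-12\varphi.
\end{equation}
We define
\[
\cT\coloneqq\cH_0\oplus\cH_2\oplus\cH_3\oplus\{u_\varphi\},
\]
where $\varphi$ ranges over all such polynomials, and we denote the orthogonal projection onto $\cT$ by $\Pi$. For $u\in\cT$, each $\theta_i$ is a quadratic form in $v$, and $\Phi(v)$ is the restriction to $v^\bot$ of a matrix whose entries are quadratic forms in $v$. Hence every $u\in\cT$ can be written as
\begin{equation}\label{eq_trivial}
u(y)=v^\tp B(y)\,v\quad\text{for }y\in F_v,\qquad\text{with a linear map }B\colon\cX\to\Sym_m.
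\end{equation}

\begin{proposition}\label{prop_gap}
There exists $c_0>0$ such that
\[
\cE(u)-\cP(u)\geq c_0(1+\mu_\ell)\norm u_0^2\qquad\text{for all $\ell$ and all }u\in\cH_\ell\cap\cT^\bot.
\]
\end{proposition}

\begin{proof}
Only $\ell\geq4$ occurs. We may replace $\cE-\cP$ by $\mathcal B$, and $\norm u_0^2$ by the equivalent quantity $\int(|\Phi^\circ|^2+\psi^2+\sum_i\theta_i^2)$. By Lemma \ref{lem_formula}, the form $\mathcal B$ acts on $\mathsf T_\ell$ and on $\mathsf V_\ell$ as multiplication by
\[
(m+\tfrac32)(\mu-2)-(2m^2+3m-1)\qquad\text{and}\qquad(m+\tfrac12)(\mu-\mu_3),
\]
respectively, and these spaces are not coupled to the other components. At $\mu_4=4(m+2)$, the first number equals $2m^2+9m+10$. The second one is positive for $\ell\geq5$. So both are at least $c\mu$ in the relevant range. On spherical harmonics of degree $\ell$, the form $\int\Gamma$ acts as multiplication by
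\[
\gamma_\ell=\frac{(3m+2)\mu-12M-4}{m+2}.
\]
Since $\gamma_4=(6m^2+26m+12)/(m+2)>1$, we have $\gamma_\ell\geq c\mu$ as well.

It remains to treat the scalar modes. They split into blocks, one for each element $\varphi$ of an orthonormal basis of spherical harmonics of even degree $\ell$. In such a block, $\Phi^\circ=\alpha\Hess^\circ\varphi$, and we identify $p,\psi,\theta,\theta_i$ with their coefficients with respect to $\varphi$. With $x=\alpha\sqrt{\mu\kappa}$, we have $\int|\Phi^\circ|^2=x^2$ and
\begin{equation}\label{eq_block}
\mathcal B(u)=A_\ell x^2+2\sqrt{\mu\kappa}\,x\psi+B_\ell\psi^2+\gamma_\ell\Big(\frac{\theta^2}{M+1}+\sum_i\theta_i^2\Big),
\end{equation}
where
\[
A_\ell=\Big(m-\frac12+\frac2{m-1}\Big)\mu-4m^2-2m,\qquad B_\ell=\frac{(m+1)\big((m-2)\mu-2m(m-1)\big)}{m^2+m+2}.
\]
We have $A_4=4m-4+8\frac{m+2}{m-1}>0$ and $B_4=\frac{(m+1)(2m^2+2m-16)}{m^2+m+2}>0$. Hence $A_\ell,B_\ell\geq c\mu$ for $\ell\geq4$.

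Let $\ell\geq6$, so that $\mu\geq6(m+4)$. It suffices to show that $A_\ell B_\ell\geq\frac{15}{14}\mu\kappa$. If $m=3$, then $A_\ell=\frac72(\mu-12)$, $B_\ell=\frac27(\mu-12)$ and $\kappa=\frac12(\mu-2)$. The ratio
\[
\frac{A_\ell B_\ell}{\mu\kappa}=\frac{2(\mu-12)^2}{\mu(\mu-2)}
\]
is increasing in $\mu$ and equals $\frac{15}{14}$ at $\mu_6=42$. If $m\geq4$, then
\[
\frac{A_\ell}\mu\geq m-\frac12+\frac2{m-1}-\frac{2m^2+m}{3(m+4)}\geq\frac83,\qquad\frac{B_\ell}\mu\geq\frac23\cdot\frac{(m+1)(m-2)}{m^2+m+2}.
\]
For the first estimate, note that the middle expression is increasing in $m$ and equals $\frac83$ at $m=4$. For the second, we used $(m-2)(m+4)\geq m(m-1)$. Since $\kappa\leq\frac{m-2}{m-1}\mu$, we obtain
\[
\frac{A_\ell B_\ell}{\mu\kappa}\geq\frac{16}9\cdot\frac{m^2-1}{m^2+m+2}\geq\frac{16}9\cdot\frac{15}{22}>\frac{15}{14}.
\]

Finally, let $\ell=4$. By \eqref{eq_norm} and \eqref{eq_trivial4}, orthogonality to $u_\varphi$ means that
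\[
\sqrt{\mu\kappa}\,x=12\Big(\frac pr+bp+\theta\Big)=12\,\frac{M\psi+\theta}{M+1}.
\]
The mixed term in \eqref{eq_block} therefore satisfies
\[
2\sqrt{\mu\kappa}\,x\psi=\frac{24\psi(M\psi+\theta)}{M+1}\geq-\frac{6\theta^2}{M(M+1)}\geq-\frac{\theta^2}{M+1}.
\]
Since $\gamma_4>1$, the form \eqref{eq_block} is positive definite on this subspace.
\end{proof}

We will apply Proposition \ref{prop_gap} to maps whose derivatives are not under control. For this purpose, the following dual form is more convenient.

\begin{corollary}\label{cor_dual}
For every smooth $u\in\cH$, there exists a smooth $\tilde u\in\cH$ with $\norm{\tilde u}_{H^2}\leq C\norm u_0$ and
\[
2\cE(u,\tilde u)-\cE(\tilde u)\geq\cP(u)+c_0\norm u_0^2-C\norm u_0\norm{\Pi u}_0.
\]
\end{corollary}

\begin{proof}
Let $C_2$ be such that $|\cP|\leq C_2\norm\cdot_0^2$, and put $h=c_0/(c_0+C_2)$. We expand $u'\coloneqq u-\Pi u=\sum_\ell u^{(\ell)}$ with $u^{(\ell)}\in\cH_\ell\cap\cT^\bot$ and define
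\[
\tilde u\coloneqq\sum_\ell\frac{u^{(\ell)}}{1+h\mu_\ell}.
\]
On the coefficients of elements of $\cH_\ell$, the eigenvalues of $\nabla^*\nabla$ lie in $[0,\mu_\ell]$. Elliptic regularity thus gives $\norm{\tilde u}_{H^2}\leq C\norm u_0$. Since $\cE\geq0$, Proposition \ref{prop_gap} implies
\begin{align*}
2\cE(u',\tilde u)-\cE(\tilde u)-\cP(u')&\geq\sum_\ell\Big(\frac{\cE(u^{(\ell)})}{1+h\mu_\ell}-\cP(u^{(\ell)})\Big)\\
&\geq\sum_\ell\frac{c_0(1+\mu_\ell)-hC_2\mu_\ell}{1+h\mu_\ell}\norm{u^{(\ell)}}_0^2=c_0\norm{u'}_0^2.
\end{align*}
The space $\cT$ is finite-dimensional, so replacing $u'$ by $u$ changes each term by at most $C\norm u_0\norm{\Pi u}_0$.
\end{proof}

\section{Convexity across the faces}\label{sect_across}

So far, we have used only the concavity of $\Lambda_K$ along the faces of $\cC$. We now use its concavity in transversal directions to bound $\cD_0$ from below. Let $K$ be smooth and let $u\coloneqq u_0$ be the facewise projection of $g$ from Section \ref{sect_along}. It is a smooth element of $\cH$.

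\begin{proposition}\label{prop_across}
For every $\delta>0$, there exists a constant $C_\delta$ such that for all smooth $\tilde u\in\cH$,
\[
\cD_0\geq2\cE(u,\tilde u)-\cE(\tilde u)-\big(\delta\norm u_0+C_\delta\norm{g-u}_0\big)\norm{\tilde u}_{H^2}-o(1)\norm{\tilde u}_{H^2}^2.
\]
The term $o(1)$ may depend on $\delta$, but not on $\tilde u$.
\end{proposition}

\begin{proof}
We write $\Lambda=\Lambda_K$. Let $\chi=\chi(Y,s)$ be a smooth function with values in $[0,1]$ and compact support in the interior of $\PSD_r\times\R^k_{\geq0}$. Near the corresponding compact subset of $\bd\cC$, the function $\Lambda_S=\lambda_{\min}(X)$ is smooth. Since $\Lambda\to\Lambda_S$ and these functions are concave, we have $D\Lambda\to D\Lambda_S$ uniformly on this subset \cite[Thm.~25.7]{roc70}. In particular, $\nabla g=o(1)$ there.

We first compute some second derivatives of $\Lambda$ at a point $(R,Y,s)$ with $\chi\neq0$. To simplify the notation, we rotate so that $R=I$ and $v=e_m$. For $z\in v^\bot$, let $j(z)\coloneqq(-vz^\tp-zv^\tp,0)\in\cX$. The curve $t\mapsto(e^{tA_\tau}Ye^{-tA_\tau},s)$ has velocity $j(Y\tau)$ at $t=0$, so $\tau\cdot\nabla g=D\Lambda[j(Y\tau)]$. Differentiating this identity in a direction $\zeta$ tangent to the face, with $\tau$ fixed, gives
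\[
\tau\cdot\partial_\zeta\nabla g=D^2\Lambda(\zeta,j(Y\tau))+D\Lambda[j(H_\zeta\tau)].
\]
The last term equals $(Y^{-1}H_\zeta\tau)\cdot\nabla g$, and hence
\begin{equation}\label{eq_mixed}
D^2\Lambda(\zeta,j(Y\tau))=\tau\cdot W_\zeta g.
\end{equation}
The acceleration of the curve is $([A_\tau,[A_\tau,Y]],0)$, and $D\Lambda_S$ maps it to $v^\tp[A_\tau,[A_\tau,Y]]v=2\tau^\tp Y\tau$. Differentiating $\Lambda$ twice along the curve, we obtain
\begin{equation}\label{eq_transversal}
D^2\Lambda(j(Y\tau),j(Y\tau))=\sum_{w,w'}\tau_w\tau_{w'}\nabla_w\nabla_{w'}g-2\tau^\tp Y\tau+o(1)|\tau|^2.
\end{equation}
By concavity, $D^2\Lambda$ is non-positive in the direction $\zeta+j(Y\tau)$. With \eqref{eq_mixed} and \eqref{eq_transversal}, this becomes
\begin{equation}\label{eq_pointwise}
-D^2g(\zeta,\zeta)\geq2\tau\cdot W_\zeta g-2\tau^\tp Y\tau+\sum_{w,w'}\tau_w\tau_{w'}\nabla_w\nabla_{w'}g-o(1)|\tau|^2.
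\end{equation}

We choose $\tau=\frac\chi2Y^{-1}W_\zeta\tilde u$. Where $\chi=0$, \eqref{eq_pointwise} then holds by the concavity of $g$ on the face. The $L^2$-norms of $\tau$ and $\nabla\tau$ are at most $C_\chi\norm{\tilde u}_{H^2}$. We sum \eqref{eq_pointwise} over $\zeta$ and integrate. In the third term on the right, we integrate $\nabla_w$ by parts and use $\nabla g=o(1)$. Since $\chi^2\leq1$, the result is
\begin{equation}\label{eq_integrated}
\cD_0\geq2\cE_\chi(g,\tilde u)-\cE(\tilde u)-o(1)\norm{\tilde u}_{H^2}^2,
\end{equation}
where $\cE_\chi$ is defined like $\cE$, with the additional weight $\chi$.

It remains to replace $\cE_\chi(g,\tilde u)$ by $\cE(u,\tilde u)$. The operator $W_\zeta$ contains one horizontal derivative and at most one derivative along the face. We integrate both by parts in $\cE_\chi(g-u,\tilde u)$. There are no boundary terms because $\chi$ has compact support, and derivatives along the face do not act on the coefficients of $\tilde u$. Therefore
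\[
|\cE_\chi(g-u,\tilde u)|\leq C_\chi\norm{g-u}_0\norm{\tilde u}_{H^2}.
\]
Now let $U$ and $\tilde U$ be the coefficient vectors of $u$ and $\tilde u$, viewed as functions on $\mathrm{SO}(m)$. After integration over $(Y,s)$, the difference $\cE(u,\tilde u)-\cE_\chi(u,\tilde u)$ takes the form $\int_{\mathrm{SO}(m)}\scpr{\nabla U,G_\chi\nabla\tilde U}$ with a constant matrix $G_\chi$. By dominated convergence, $G_\chi\to0$ as $\chi\uparrow1$. One more integration by parts shows that
\[
|\cE(u,\tilde u)-\cE_\chi(u,\tilde u)|\leq C|G_\chi|\,\norm u_0\norm{\tilde u}_{H^2}.
\]
Choosing $\chi$ with $2C|G_\chi|\leq\delta$, the claim follows from \eqref{eq_integrated}.
\end{proof}

\section{Proof of the main result}\label{sect_proof}

We fix $\eta\in(0,1]$ with $C_1\eta\leq c_0$, where $C_1$ and $c_0$ are the constants from Propositions \ref{prop_expansion} and \ref{prop_gap}. The last ingredient is a good affine position.

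\begin{lemma}\label{lem_position}
Let $K_j\to S$ be a sequence of smooth convex bodies. After replacing each $K_j$ by a suitable affine image, we still have $K_j\to S$, and in addition
\[
\norm{\Pi u_0}_0+\sum_{i=1}^k\norm{u_i}_i=o(\norm g).
\]
\end{lemma}

\begin{proof}
The affine maps $A$ with $\varepsilon(A(K_j))\leq\frac1{2T}$ form a compact set. We replace $K_j$ by an image that minimizes $\norm g$ over this set. Then $\norm g\to0$. The functions $\Lambda_{K_j}$ are uniformly Lipschitz and $\sum_i\pi_i$ has full support in $\bd\cC$, so $\varepsilon(K_j)\to0$. In particular, the constraint is inactive for large $j$.

For a linear map $B\colon\cX\to\cX$, we put $g^B(y)\coloneqq D\Lambda_S(y)[By]$, which is defined $\pi_i$-almost everywhere for each $i$. On $F_v$, it equals $v^\tp(By)_Xv$, where $(By)_X$ denotes the matrix component. On the $i$-th facet, it equals $(By)_{s_i}/\eta$. We claim that
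\begin{equation}\label{eq_orth}
\sum_{i=0}^k\E_i[g\,g^B]=o(\norm g).
\end{equation}
The maps $B_0(X,s)=(HX+XH,h_1s_1,\dots,h_ks_k)$ with $H\in\Sym_m$ and $h\in\R^k$ satisfy $g^{B_0}=0$, and every linear functional on $\cX$ is of the form $\tr\circ B_0$. We may therefore assume that $\tr\circ B=0$. Then $(I+tB)^{-1}K_j$ is an affine image of $K_j$ in $\{\tr=1\}$. Its boundary function $g_t$ is determined by $\Lambda_{K_j}\big((I+tB)(y-g_t(y)\mathbf e)\big)=0$, so
\[
\dot g_0(y)=D\Lambda_{K_j}(y)\big[B(y-g(y)\mathbf e)\big].
\]
By minimality, $\sum_i\E_i[g\dot g_0]=0$. The gradients $D\Lambda_{K_j}$ are uniformly bounded and converge to $D\Lambda_S$ wherever the latter exists. Hence $\norm{\dot g_0-g^B}\to0$, which proves \eqref{eq_orth}.

The components $(By)_X$ and $(By)_{s_i}$ can be chosen independently of each other. By \eqref{eq_trivial}, the functions $g^B$ thus include every element of $\cT$ and every linear function on a single facet, each extended by zero. These functions span a finite-dimensional space, so the lemma follows from \eqref{eq_orth}.
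\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $d(K)\coloneqq\inf_A\vol(A(K)\mathbin\triangle S)$. This function is continuous, because the infimum may be restricted to maps with locally uniformly bounded determinant. It vanishes only on affine images of $S$, because convergence of convex bodies to $S$ in the symmetric difference metric implies Hausdorff convergence. By approximation, it suffices to prove the stated inequality for smooth bodies.

We assume towards a contradiction that there are smooth bodies $K_j\to S$ with $L_{K_j}>L_S-d(K_j)^2/j$. Both sides are affine invariants, so we may put $K_j$ in the position of Lemma \ref{lem_position}. We drop the index $j$. Since $S$ is not smooth, we have $\norm g>0$. Proposition \ref{prop_expansion} gives $d(K)=O(\norm g)$, and Lemma \ref{lem_upper} then yields
\begin{equation}\label{eq_assumption}
\int\omega\dint\nu\geq-o(\norm g^2).
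\end{equation}
Comparing this with Proposition \ref{prop_expansion} and \eqref{eq_D}, we see that $\cD_i=O(\norm g^2)$ for $i=0,\dots,k$. By Lemma \ref{lem_hardy}, it follows that $\norm{g-u_i}_i=o(\norm g)$. Writing $u=u_0$ and using Lemma \ref{lem_position}, we conclude that
\[
\norm{g-u}_0+\norm{\Pi u}_0+\sum_{i=1}^k\norm g_i=o(\norm g),\qquad\norm u_0=(1+o(1))\norm g.
\]
In particular, $\cP(g)=\cP(u)+o(\norm g^2)$. We now apply Proposition \ref{prop_across} to the map $\tilde u$ from Corollary \ref{cor_dual}. For every $\delta>0$, this gives
\[
\cD_0\geq\cP(g)+\big(c_0-C\delta-o(1)\big)\norm g^2.
\]
We choose $\delta$ with $C\delta\leq c_0/3$ and return to Proposition \ref{prop_expansion}. Discarding the non-positive terms $-\eta\cD_i$ for $i\geq1$, we obtain
\[
\int\omega\dint\nu\leq\Big(-\frac{2m}3c_0+C_1\eta+o(1)\Big)\norm g^2\leq(-c_0+o(1))\norm g^2.
\]
This contradicts \eqref{eq_assumption}.
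\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_main}]
Every $m\geq3$ with $\frac12m(m+1)\leq n+1$ gives a local maximizer $S_{m,k}$ of dimension $n$, and there are $\lfloor\frac12(\sqrt{8n+9}-5)\rfloor$ such values of $m$. The set of extreme points of $S_{m,k}$ consists of a real projective space of dimension $m-1$ and $k$ isolated points. So these bodies are not polytopes, and they are pairwise affinely inequivalent.

The left-hand side of \eqref{eq_cone} vanishes for the standard simplex. For $S_{m,k}$, we have $\det\Sigma_S=a^M$, and $Z_S$ is a multivariate Gamma integral \cite[Ch.~2]{mui82}. Therefore
\[
\Big(\frac{L_{S_{m,k}}}{L_{\Delta_n}}\Big)^n=\frac{a^{M/2}}{(2\pi)^{m(m-1)/4}\prod_{j=2}^{m+1}\Gamma(j/2)},
\]
where $\Gamma$ now denotes the Gamma function. By Stirling's formula, the $M$-th root of the right-hand side tends to $e^{3/4}/\sqrt{2\pi}$ as $m\to\infty$. If $n\to\infty$ and $M/n\to\lambda\in[0,1]$, it follows that $L_{S_{m,k}}\to e^{-1}(e^{3/4}/\sqrt{2\pi})^\lambda$. Every $\lambda\in[0,1]$ can be realized in this way.
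\end{proof}

\section{Concluding remarks}\label{sect_concluding}

Theorem \ref{thm_main} rests on the explicit coefficients in Lemma \ref{lem_formula}, and for $m=3$ and $\ell=6$ there is little room to spare. Affine invariance offers an independent check of these coefficients. Let $k=0$, and let $u=g^B$ for a linear map $B$ that acts on the trace-free matrices and annihilates $I$. Then $m(\cP-\cE)(u)$ has to equal the second-order term that was discarded in Lemma \ref{lem_upper}, which is the squared Hilbert--Schmidt norm of the symmetric part of $B$. The space $\mathsf V_3$ corresponds to antisymmetric maps $B$, and the multiplier $(m+\frac12)(\mu-\mu_3)$ does vanish there. For $m=3$ and $u=u_\varphi$ with $\int\varphi^2=1$, formula \eqref{eq_block} gives $\mathcal B(u)=-6048$, and both quantities equal $5670$.

Our examples begin in dimension five, while triangles are the only local maximizers in the plane. This leaves two dimensions undecided. We also do not know whether a curved boundary is needed.

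\begin{problem}
Are the simplices the only local maximizers in dimensions three and four? Is there, in any dimension, a polytopal local maximizer other than the simplex?
\end{problem}

Theorem \ref{thm_main} does not decide the questions from \cite[Sect.~7]{kip24} on whether a local maximizer or its polar can be Minkowski decomposable. It does show that the necessary conditions obtained there, and any future strengthening of them, are satisfied by bodies with infinitely many extreme points.

Finally, the identity in Lemma \ref{lem_stein} is a statement about Wishart distributions, which exist on every symmetric cone. It seems likely that the complex, quaternionic and octonionic spectraplexes of rank at least three, as well as joins of several spectraplexes, are local maximizers too. We have not proved this. It would require an analogue of Proposition \ref{prop_gap} on the other projective spaces and, for joins, an analysis of the ridges between two curved parts.

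\end{document}
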